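\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Conv}[Thm]{Convention}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\s}{\mathfrak{s}}

\begin{document}
\title{A Bott--Samelson theorem for the nonlinear Maslov index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the closed manifolds $B$ for which Floer theory, in its sheaf-theoretic form, yields a nonlinear Maslov index on the unit cotangent bundle $S^*B$. Such an index exists if and only if $B$ has finite fundamental group and the rational cohomology of its universal cover is generated by one element. In all other cases every contact isotopy is dominated, in the order defined by the unit of symplectic homology, by a product of a bounded number of conjugates of a short geodesic flow. The obstruction is the inertness of the top cell of $B$.
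\end{abstract}
\maketitle

\section{Introduction}

Givental's asymptotic nonlinear Maslov index \cite{Giv} is a monotone homogeneous quasimorphism on the universal cover of the contactomorphism group of $\R\mathrm{P}^{2n-1}$. It has been extended to lens spaces \cite{GKPS} and to certain prequantization spaces \cite{BZ,Zap}. An analogue for quotients of fillable manifolds is developed in \cite{CKZ}.

Givental proposed to reach general contact manifolds through Floer theory. Albers and Frauenfelder \cite{AF} took up this proposal. They counted discriminant points homologically, used the growth rate of the count in place of the index, and obtained a Bott--Samelson theorem for positive loops on unit cotangent bundles. Later the spectral invariant of the unit was shown to give \emph{partial} quasimorphisms, see \cite{AM,DUZ}. The question remains when Floer theory gives a genuine index. In this article we answer it for all unit cotangent bundles.

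Let $B$ be a closed connected Riemannian manifold of dimension $n\geq2$. Let $G$ be the universal cover of $\Cont_0(S^*B)$ and $R_t\in G$ the geodesic flow. The group $G$ carries the order $\leq$ of Eliashberg and Polterovich \cite{EP}. Floer theory sees it through a bi-invariant preorder $\preceq$, the \emph{Floer order}: $1\preceq\varphi$ means that the unit of symplectic homology comes from the Floer homology of $\varphi$. We define it by means of sheaf quantization in Definition \ref{def:order}. The relation $\psi\leq\varphi$ implies $\psi\preceq\varphi$, and the spectral invariant of the unit is
\[
\s(\varphi):=\sup\{T\mid R_T\preceq\varphi\}\;.
\]
By a \emph{Floer-theoretic nonlinear Maslov index} we mean a nonzero homogeneous quasimorphism $\mu:G\to\R$ such that $\psi\preceq\varphi$ implies $\mu(\psi)\leq\mu(\varphi)$. In the next two theorems the coefficients are rational.

\begin{Thm}\label{thm:main}
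The following are equivalent.
\begin{enumerate}
\item[(i)] $\pi_1(B)$ is finite and the rational cohomology ring of the universal cover of $B$ is generated by one element.
\item[(ii)] $S^*B$ carries a Floer-theoretic nonlinear Maslov index.
\item[(iii)] For every $N$ the spectral invariant $\s$ is bounded from above on the set of products of $N$ conjugates of $R_1$.
\end{enumerate}
\end{Thm}

The main point is the obstruction, which we prove in the following form.

\begin{Thm}\label{thm:bounded}
Assume that \textup{(i)} fails. Then for every $\varepsilon>0$ there is an $N$ such that each $\varphi\in G$ satisfies $\varphi\preceq h$ for some product $h$ of $N$ conjugates of $R_\varepsilon$.
\end{Thm}

Conjugates of a short geodesic flow have no discriminant points at positive times. So unless (i) holds, a fixed number of paths which avoid the discriminant can have a product with arbitrarily large spectral invariant. The obstructions to positive loops in \cite{AF} and \cite{CN} both follow at once, see Corollary \ref{cor:loops}.

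The proof rests on a fact from rational homotopy theory. If (i) fails, all the homology of the loop space of $B$ is carried by loops which miss a point $q$. For simply connected $B$ this is a theorem of Halperin and Lemaire \cite{HL}. Contact isotopies supported away from the fibre $S^*_qB$ can therefore do almost all the work of the geodesic flow. As they fix this fibre, they can be absorbed into conjugations. If (i) holds, the images of the fibre are instead totally ordered up to a bounded error, and the index is a translation number.

Theorems \ref{thm:main} and \ref{thm:bounded} concern the order $\preceq$. We do not know in general whether (i) is also necessary for a quasimorphism which is only monotone for $\leq$. For products, such as tori, we show that no such quasimorphism exists, see Proposition \ref{prop:products}.

\section{Positive contact isotopies and the Floer order}

We fix a field $k$ and a point $q\in B$. We write $\Sh(X)$ for the stable $\infty$-category of sheaves of complexes of $k$-vector spaces on $X$, and $\Loc(X)$ for the locally constant ones, which we call local systems. All functors are derived, and $\Gamma=\Gamma(B;\cdot)$. The constant sheaf on a locally closed set $A$, extended by zero, is $k_A$. The dualizing complex of $B$ is $\omega$. The cotangent fibre is represented by the skyscraper sheaf
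\[
F:=k_{\{q\}}\;.
\]
A kernel $K\in\Sh(B\times B)$ defines the colimit-preserving functor $X\mapsto KX=p_{1!}(K\otimes p_2^*X)$. We write $KK'$ for the convolution of kernels and $f*f'$ for the convolution of morphisms. The unit is $k_\Delta$.

Let $\Sh_q(B)$ consist of the sheaves which are locally constant on $\dot B:=B\setminus\{q\}$. Equivalently, their microsupport in $S^*B$ lies in $S_q^*B$. The inclusions of $\Loc(B)$ and $\Sh_q(B)$ into $\Sh(B)$ have left adjoints $\LL$ and $\Pi$. We use the following known results. Parts (a)--(c) are from \cite[Sections 3 and 4]{GKS}, in the setting of \cite{Kuo}, and (d) is \cite[Theorem 1.2]{Kuo}.

\begin{Thm}[Guillermou--Kashiwara--Schapira, Kuo]\label{thm:GKS}\
\begin{enumerate}
\item[(a)] Each $\varphi\in G$ has a bounded kernel $K_\varphi$, with $K_{\mathrm{id}}=k_\Delta$ and $K_{\varphi\psi}\cong K_\varphi K_\psi$. Let $\varphi$ be generated by the homogeneous Hamiltonian $h_t$. Then $K_\varphi X$ is the time one slice of the unique sheaf on $B\times[0,1]$ which extends $X$ and has microsupport in $\{\tau=-h_t\}$. The functor $K_\varphi$ moves microsupports in $S^*B$ by the time one map.
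\item[(b)] If $h_t\geq0$ there is a continuation morphism $c_\varphi:k_\Delta\to K_\varphi$. If $h_t$ vanishes near the microsupport of $X$ in $S^*B$, the family in \textup{(a)} is constant and $c_\varphi(X)$ is the resulting isomorphism.
\item[(c)] Write $K_t$ and $c_t$ for $\varphi=R_t$. For $t>0$ below the injectivity radius $K_t\cong p_1^*\omega\otimes k_{\{d(x,y)<t\}}$.
\item[(d)] The unit $X\to\LL X$ is the filtered colimit of the morphisms $c_g(X):X\to K_gX$ over non-negative isotopies $g$. The unit $X\to\Pi X$ is the same colimit over those $g$ which are compactly supported in $S^*B\setminus S^*_qB$.
\end{enumerate}
\end{Thm}

For a local system $Q$ the family in (a) is constant. This gives a natural isomorphism $\theta_\varphi:K_\varphi Q\to Q$ which is compatible with products in $G$. In particular $\LL K_\varphi\cong K_\varphi\LL\cong\LL$. Uniqueness in (a) also gives
\begin{equation}\label{eq:tensor}
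K_\varphi(X\otimes Q)\cong (K_\varphi X)\otimes Q\;.
\end{equation}
The dual of $\Gamma(X\otimes Q)$ is the complex of morphisms from $X$ to the local system $\mathcal{H}om(Q,\omega)$. So the functor $\Gamma(\,\cdot\otimes Q)$ turns $X\to\LL X$ into an isomorphism. Taking $Q=k_B$ we get $\Gamma K_\varphi\cong\Gamma$. Using the same fact twice we get, naturally in $X$,
\begin{equation}\label{eq:stalk}
\Gamma(X\otimes\LL F)\cong\Gamma(\LL X\otimes\LL F)\cong\Gamma(\LL X\otimes F)=(\LL X)_q\;.
\end{equation}

\begin{Def}\label{def:order}
A morphism $f:K_\psi\to K_\varphi$ is \emph{unital} if the natural transformation which it induces on $\Loc(B)$ is $\theta_\varphi^{-1}\theta_\psi$. We write $\psi\preceq\varphi$ if a unital morphism $K_\psi\to K_\varphi$ exists.
\end{Def}

\begin{Rmk}
The natural endomorphisms of the identity of $\Loc(B)$ form the Hochschild cohomology of $C_*(\Omega B)$. This is free loop space homology, that is, the symplectic homology of $T^*B$ with the usual twisting of signs. The space $\Hom^*(k_\Delta,K_\varphi)$ is the sheaf model of the Floer homology of $\varphi$. Thus $1\preceq\varphi$ says that the unit lies in its image. A comparison with holomorphic curves in a closely related setting is given in \cite{KSZ}. We neither use nor prove such a comparison.
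\end{Rmk}

\begin{Lemma}\label{lem:order}
The relation $\preceq$ is a bi-invariant preorder, and $\psi\leq\varphi$ implies $\psi\preceq\varphi$. A unital morphism induces an isomorphism $\Gamma(K_\psi X)\to\Gamma(K_\varphi X)$ for each $X$. For $\varepsilon>0$ we have $R_\varepsilon\not\preceq1$.
\end{Lemma}

\begin{proof}
Identities and continuation morphisms are unital. So are compositions and convolutions of unital morphisms. This proves the first sentence. For the second, replace $X$ by $\LL X$, which does not change either side. For the third we may assume that $\varepsilon$ is small. Then $K_\varepsilon F\cong k_U[n]$ for an open ball $U$. Every morphism $k_U[n]\to F$ is zero, so none induces an isomorphism on $\Gamma$.
\end{proof}

Each $\varphi\in G$ satisfies $R_{-T}\leq\varphi\leq R_T$ for large $T$. Hence $\s$ is finite and $\s(R_T)=T$.

\begin{Conv}
From now on $\rho>0$ is less than half the injectivity radius, and $U$ is the open ball of radius $\rho$ around $q$. Thus $K_\rho F\cong k_U[n]$. We set
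\[
\U:=\LL k_U\;,\qquad H:=H_*(\Omega B;k)\;.
\]
The local system $\U$ corepresents the stalk at $q$. Under the equivalence of $\Loc(B)$ with modules over $C_*(\Omega B)$ it is the free module of rank one. In particular $H^{-j}(\U_q)=H_j$ and $\LL F\cong\U[n]$.
\end{Conv}

\section{Inert top cells}

\begin{Def}
We say that the top cell of $B$ is \emph{inert over $k$} if $H_*(\Omega\dot B;k)\to H_*(\Omega B;k)$ is surjective.
\end{Def}

This does not depend on the choice of $q$.

\begin{Prop}\label{prop:inert}
If $\pi_1(B)$ is infinite, the top cell is inert over every field. If condition \textup{(i)} of Theorem \ref{thm:main} fails, it is inert over $\Q$.
\end{Prop}

\begin{proof}
Let $p:\widetilde B\to B$ be the universal cover. Since $\pi_1(\dot B)\to\pi_1(B)$ is onto, it suffices to show that $p^{-1}(\dot B)\to\widetilde B$ is onto on loop space homology.

If $\pi_1(B)$ is infinite, then $\widetilde B$ is an open manifold. It is homotopy equivalent to a complex of dimension less than $n$. A map from such a complex can be pushed off the discrete set $p^{-1}(q)$. Hence the inclusion has a right homotopy inverse.

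If $\pi_1(B)$ is finite, then $p^{-1}(\dot B)$ contains the complement of a ball in $\widetilde B$. We apply \cite[Theorem 5.1]{HL}: for a closed simply connected manifold whose rational cohomology ring is not generated by one element, the inclusion of the complement of a ball is onto on rational homotopy groups. By the Milnor--Moore theorem it is then onto on rational loop space homology.
\end{proof}

The next proposition says that two rounds of wrapping away from the fibre, each preceded by a short push, achieve as much as unlimited wrapping.

\begin{Prop}\label{prop:key}
Assume that the top cell is inert over $k$. Then the composition
\[
F\longrightarrow K_\rho F\longrightarrow\Pi K_\rho F\longrightarrow K_\rho\Pi K_\rho F\longrightarrow\Pi K_\rho\Pi K_\rho F
\]
of continuation morphisms and units factors through a local system.
\end{Prop}

\begin{proof}
Choose a small open ball $D\subset U\setminus\{q\}$ and set
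\[
E:=\Pi k_D\;,\qquad E':=\Pi k_U\;,\qquad Y:=\Pi K_\rho E'\;.
\]
Let $\iota:E\to E'$ be induced by $k_D\to k_U$. Let $u:E'\to\LL E'=\U$ be the unit, and let $t$ be the composition $E'\to K_\rho E'\to Y$. Since $\Pi K_\rho F\cong E'[n]$, it suffices to factor $t$ through $\U$. We use the following facts.
\begin{itemize}
\item On $\Sh_q(B)$ the objects $E$ and $E'$ corepresent sections over $D$ and $U$. In particular $\LL\iota$ is an isomorphism.
\item $\Pi$ does not change the stalk at $q$. Indeed $F\in\Sh_q(B)$, and morphisms to $F$ are dual to this stalk. So $E_q=0$ and $E'_q=k$.
\item $E$ is the extension by zero of the free module on $\dot B$. On stalks over $D$ the morphism $u\iota$ is $C_*(\Omega\dot B)\to C_*(\Omega B)$.
\item $E$, $E'$ and $\U$ have no cohomology sheaves in positive degrees, since $\Sh_q(B)$ and $\Loc(B)$ are stable under truncation.
\end{itemize}

\noindent\textbf{Step 1:} A model for $\U$.

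Extend $1\in H_0$ by homogeneous elements $b_i\in H_{d_i}$ to a basis of $H$. We regard them as morphisms $b_i:E'[d_i]\to\U$. By inertness there are $a_i:E[d_i]\to E$ with $u\iota a_i=b_i\iota$. Let $X$ be the homotopy pushout of
\[
E'\xleftarrow{\ (\iota a_i)\ }\bigoplus_iE[d_i]\xrightarrow{\ \oplus\iota\ }\bigoplus_iE'[d_i]\;.
\]
Then $u$ and the $b_i$ define a morphism $v:X\to\U$. We claim that it is an isomorphism, for a suitable choice of the $a_i$ if $n=2$.

The stalk $X_q$ is $k\oplus\bigoplus_ik[d_i]$, and $v$ sends its generators to $1$ and the $b_i$. So $C:=\Cone(v)$ has zero stalk at $q$. It is therefore the extension by zero of a local system $M$ on $\dot B$. Moreover $\LL C=0$, since $\LL\iota$ and $\LL u$ are isomorphisms.

Let $n\geq3$ and suppose $M\neq0$. It vanishes in positive degrees, so it has a highest nonzero cohomology sheaf, say in degree $j$. As $\pi_1(\dot B)=\pi_1(B)$, this sheaf extends to a local system $Q$ on $B$. Truncation gives a nonzero morphism $C\to Q[-j]$. This contradicts $\LL C=0$.

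Let $n=2$. Inertness excludes $S^2$ and $\R\mathrm{P}^2$, so $B$ is aspherical and $H=k[\pi]$ with $\pi=\pi_1(B)$. Write $\pi$ as the quotient of the free group $\Phi=\pi_1(\dot B)$ by the normal closure $\Phi_0$ of the loop $z$ around $q$. The element $z$ is not a proper power. By the Cohen--Lyndon theorem \cite{CL} there are lifts $a_\gamma\in\Phi$ of the elements $\gamma\in\pi$ such that the $a_\gamma^{-1}za_\gamma$ form a free basis of $\Phi_0$. We may assume $a_1=1$. We take the basis $\pi$ of $H$ and these lifts. On $\dot B$ we have $E=k[\Phi]$, and $E'$ is the cone of the endomorphism $1\mapsto z-1$ of $E$. Hence $X|_{\dot B}$ is the cone of
\[
\bigoplus_{\gamma\in\pi}k[\Phi]\longrightarrow k[\Phi]\;,\qquad 1_\gamma\mapsto(z-1)a_\gamma=a_\gamma(a_\gamma^{-1}za_\gamma-1)\;.
\]
These elements are a free basis of the kernel of $k[\Phi]\to k[\pi]$ as a left module. So again $M=0$.

\medskip
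\noindent\textbf{Step 2:} The morphism $t$ extends over $X$.

The microsupport of $K_\rho E'$ in $S^*B$ lies in $R_\rho(S_q^*B)$, which projects to $\partial U$. So $K_\rho E'$ is constant on the ball $U$, and every cohomology class of it over $D$ extends over $U$. We apply this to the image of $\iota a_i\in H^{-d_i}(D;E')$ and map the extension to $Y$. This gives a morphism $E'[d_i]\to Y$ whose composition with $\iota$ is $t\iota a_i$. Together with $t$ these morphisms define $X\to Y$. By Step 1 the proposition follows.
\end{proof}

\section{Bounded products of short flows}

In this section the top cell is inert over $k$. For a conjugate $\gamma R_\rho\gamma^{-1}$ we have the unital morphism $K_\gamma c_\rho K_\gamma^{-1}:k_\Delta\to K_{\gamma R_\rho\gamma^{-1}}$. If $h$ is given as a product of such conjugates, we denote by $c_h:k_\Delta\to K_h$ the convolution of these morphisms.

\begin{Lemma}\label{lem:fibre}
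Let $\Theta$ be a colimit-preserving functor from $\Sh(B)$ to complexes which vanishes on $\Loc(B)$, and let $\xi\in H^*\Theta(F)$. Then there is a product $h$ of two conjugates of $R_\rho$ such that $c_h(F):F\to K_hF$ maps $\xi$ to zero.
\end{Lemma}

\begin{proof}
By Proposition \ref{prop:key} the class $\xi$ vanishes in $\Theta(\Pi K_\rho\Pi K_\rho F)$. We apply Theorem \ref{thm:GKS}(d) twice. It gives non-negative isotopies $g_1,g_2$, supported away from $S_q^*B$, such that $\xi$ is killed by
\[
w:=(c_{g_2}*c_\rho*c_{g_1}*c_\rho)(F):F\longrightarrow K_{g_2}K_\rho K_{g_1}K_\rho F\;.
\]
We set $g:=g_2g_1$ and $h:=(g_2R_\rho g_2^{-1})(gR_\rho g^{-1})$. Then $hg=g_2R_\rho g_1R_\rho$. The morphism $e:=(c_{g_2}*c_{g_1})(F):F\to K_gF$ is an isomorphism by Theorem \ref{thm:GKS}(b). By naturality
\[
w=c_h(K_gF)\circ e=K_h(e)\circ c_h(F)\;.
\]
Since $K_h(e)$ is an isomorphism, $c_h(F)$ kills $\xi$.
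\end{proof}

We now pass from the fibre to the diagonal. For a kernel $M$ we set
\[
\HH(M):=\Delta^*M\otimes\omega^{-1}\in\Sh(B)\;.
\]
There is a natural morphism $\HH(M)\to\Delta^!M$, see \cite[Proposition 3.1.11]{KS}. It gives a natural map
\begin{equation}\label{eq:trace}
H^0(B;\HH(M))\longrightarrow\Hom(k_\Delta,M)\;,
\end{equation}
which is bijective if $M$ is locally constant near $\Delta$. We call a kernel $M$ \emph{null} if $MQ=0$ for all $Q\in\Loc(B)$. If $M$ is null, so is $MK_\varphi$.

\begin{Lemma}\label{lem:local}
Let $M$ be null, let $A\subset U$ be locally closed and let $\xi\in H_c^*(A;\HH(M))$. Then there is a product $h'$ of four conjugates of $R_\rho$ such that $Mc_{h'}:M\to MK_{h'}$ maps $\xi$ to zero.
\end{Lemma}

\begin{proof}
For a kernel $K$ the sheaf $\HH(MK)|_U$ depends only on $K|_{B\times U}$. So we work on $B\times U$. There we have the inclusions
\[
\Delta\subset U\times U\;,\qquad\{q\}\times U\subset\{d(x,y)<\rho\}
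\]
of closed submanifolds of codimension $n$ in open sets. By Theorem \ref{thm:GKS}(c) their Gysin morphisms are
\[
\alpha:k_\Delta\to K_\rho F\boxtimes k_U\;,\qquad\beta:F\boxtimes k_U\to K_\rho\;.
\]
Both become isomorphisms after integration over the first factor. So $K_\rho(\beta)\circ\alpha:k_\Delta\to K_{2\rho}$ is nonzero. The space of such morphisms over $B\times U$ is $H^0(U;k)=k$. After rescaling $\alpha$ we may assume $K_\rho(\beta)\circ\alpha=c_\rho*c_\rho$.

Let $h$ be any product of conjugates of $R_\rho$ and put $h':=R_\rho hR_\rho$. By naturality of $c_h$, the restriction of $c_{h'}=c_\rho*c_h*c_\rho$ to $B\times U$ is
\begin{equation}\label{eq:factor}
k_\Delta\xrightarrow{\ \alpha\ }K_\rho F\boxtimes k_U\xrightarrow{\ K_\rho c_h(F)\ }K_\rho K_hF\boxtimes k_U\xrightarrow{\ K_\rho K_h\beta\ }K_\rho K_hK_\rho\;.
\end{equation}
The functor
\[
\Theta(X):=\Gamma_c\big(A;\HH(M(K_\rho X\boxtimes k_U))\big)=\Gamma_c(A;MK_\rho X\otimes\omega^{-1})
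\]
preserves colimits and vanishes on $\Loc(B)$. The first arrow of \eqref{eq:factor} sends $\xi$ to a class in $H^*\Theta(F)$. We choose $h$ by Lemma \ref{lem:fibre} so that the second arrow kills this class.
\end{proof}

\begin{Thm}\label{thm:domination}
Let the top cell of $B$ be inert over $k$, and let $B$ be covered by $m$ open balls of radius $\rho$. Then for every $T>0$ there is a product $h$ of $4m$ conjugates of $R_\rho$ with $R_T\preceq h$.
\end{Thm}

\begin{proof}
Let $c:K_{-T}\to K_\rho$ be the continuation morphism. Its cone $M$ is null. Since $K_\rho$ is locally constant near $\Delta$, there is a class $e\in H^0(B;\HH(K_\rho))$ which \eqref{eq:trace} sends to $c_\rho$. Let $\xi$ be its image in $H^0(B;\HH(M))$.

Denote the balls by $U_1,\dots,U_m$. We set $V_j:=U_1\cup\dots\cup U_j$ and $A_j:=V_j\setminus V_{j-1}\subset U_j$. For every kernel $M'$ we have the exact sequence
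\[
H^0_c(V_{j-1};\HH(M'))\longrightarrow H^0_c(V_j;\HH(M'))\longrightarrow H^0_c(A_j;\HH(M'))\;.
\]
Let $M'$ be null and take a class in the middle term. We apply Lemma \ref{lem:local} to its image on the right, with $q$ the centre of $U_j$. It shows that for a product $h'$ of four conjugates the image of the class under $M'c_{h'}$ comes from $H^0_c(V_{j-1};\HH(M'K_{h'}))$. We start with $\xi$ on $V_m=B$ and descend to $V_0=\emptyset$. The result is a product $h$ of $4m$ conjugates such that $Mc_h$ kills $\xi$.

Now $MK_h$ is the cone of $cK_h:K_{-T}K_h\to K_\rho K_h$. Hence the image of $e$ in $H^0(B;\HH(K_\rho K_h))$ lifts to $H^0(B;\HH(K_{-T}K_h))$. By \eqref{eq:trace} the lift gives a morphism
\[
f:k_\Delta\to K_{-T}K_h\qquad\text{with}\qquad(cK_h)\circ f=c_\rho*c_h\;.
\]
Since $cK_h$ and $c_\rho*c_h$ are unital, so is $f$. Thus $1\preceq R_{-T}h$, that is, $R_T\preceq h$.
\end{proof}

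\section{A nonlinear Maslov index (monogenic case)}

\begin{Thm}\label{thm:existence}
Assume that $\pi_1(B)$ is finite and that $H^*(\widetilde B;k)$ is generated by one element. Then $G$ carries a nonzero homogeneous quasimorphism which is monotone for the Floer order over $k$.
\end{Thm}

Until the last step of the proof we assume that $B$ is simply connected. We write $H^*(B;k)=k[x]/(x^{m+1})$ with $a:=\deg x\geq2$ and $n=am$.

\begin{Lemma}\label{lem:topology}
The algebra $H$ is finitely generated and of infinite dimension. For $y\in B\setminus U$ the restriction $H^*(B\setminus U;\U)\to H^*(\U_y)$ is nonzero.
\end{Lemma}

\begin{proof}
The Eilenberg--Moore spectral sequence is a spectral sequence of algebras from $\mathrm{Ext}_{H^*(B)}(k,k)$ to $H$. Each $\mathrm{Ext}^s$ has dimension one, and the Ext algebra is generated by $\mathrm{Ext}^1$ and $\mathrm{Ext}^2$. The total degree of $\mathrm{Ext}^{2j}$ is $j(n+a-2)$, and that of $\mathrm{Ext}^{2j+1}$ is larger by $a-1$. So the total degree increases with $s$. Differentials raise $s$ and lower the total degree, hence they vanish. This proves the first claim. It also shows that $H_{a-1}\neq0$ and that $H_i=0$ for $a\leq i\leq n-2$.

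Consider the spectral sequence $H^p(B\setminus U)\otimes H_i\Rightarrow H^{p-i}(B\setminus U;\U)$. The differentials starting at $H^0\otimes H_{a-1}$ land in $H^p\otimes H_{a+p-2}$ with $p\geq2$. The first factor vanishes unless $a\leq p\leq n-a$. In that range the second factor vanishes. So $H_{a-1}$ survives, which proves the second claim.
\end{proof}

We have $\Gamma(K_\varphi F)=k$ for every $\varphi\in G$. We write
\[
\psi\sqsubseteq\varphi
\]
if some morphism $K_\psi F\to K_\varphi F$ induces an isomorphism on $\Gamma$. This preorder is invariant under left multiplication. By Lemma \ref{lem:order} it is implied by $\preceq$.

\begin{Lemma}\label{lem:component}
Let $f:K_\psi F\to K_\varphi F[i]$ be a morphism with $\LL f\neq0$. Then $\psi\sqsubseteq\varphi$.
\end{Lemma}

\begin{proof}
The source of $\LL f$ is a shift of the free module, so $\LL f$ is nonzero on the cohomology of the stalk at $q$. By \eqref{eq:stalk} the morphism
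\[
f\otimes\U:K_\psi F\otimes\U\to K_\varphi F\otimes\U[i]
\]
is nonzero on $H^*\Gamma$. By \eqref{eq:tensor} its source is $K_\psi(F\otimes\U_q)$, a direct sum of shifts of $K_\psi F$. In the same way its target is a direct sum of shifts of $K_\varphi F$. Since $\Gamma$ commutes with sums, one matrix entry of $f\otimes\U$ is nonzero on $H^*\Gamma$. This entry has degree zero and is the required morphism.
\end{proof}

A germ of a cohomology class of a sheaf $X$ at $q$ defines a morphism from a shift of $F$ to $X$, through the Gysin morphism from $F[-n]$ to the constant sheaf on a small ball. For local systems every such morphism arises in this way. Stalks commute with colimits, so Theorem \ref{thm:GKS}(d) implies:
\begin{equation}\label{eq:lift}
\parbox{0.85\textwidth}{Finitely many given elements of $\Hom^*(F,\LL X)$ lift to $\Hom^*(F,K_rX)$ for all sufficiently large $r\geq1$.}
\end{equation}

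\begin{Prop}\label{prop:total}
For sufficiently large $r\geq1$ every $\varphi\in G$ satisfies $\varphi\sqsubseteq1$ or $r^{-1}\sqsubseteq\varphi$.
\end{Prop}

\begin{proof}
\noindent\textbf{Step 1:} The choice of $r$.

Let $Z$ be the cone of the Gysin morphism $F[-n]\to k_B$. Let $\sigma_0:k_B\to\LL F$ generate $H^0\Gamma(\LL F)=k$. It has at most one extension $\delta:Z\to\LL F$, because $\Hom(F[1-n],\LL F)=H_{1-n}=0$. For $y\in B\setminus U$ an extension is given, up to a scalar, by
\[
Z\longrightarrow k_{B\setminus U}\longrightarrow k_{\{y\}}\longrightarrow\LL k_{\{y\}}\cong\LL F\;.
\]
The first arrow becomes an isomorphism under $\LL$, as $F[-n]\to k_U$ does. So by \eqref{eq:stalk} the stalk of $\LL\delta$ at $q$ is the restriction of $\LL F$ from $B\setminus U$ to $y$. By Lemma \ref{lem:topology} it is nonzero on cohomology. Hence some element of $\Hom^*(F,\LL Z)$ has a nonzero image under $\LL\delta$. We lift it by \eqref{eq:lift} and apply $K_r^{-1}$. For all large $r$ this gives a morphism
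\[
b:K_r^{-1}F\to Z[i]\qquad\text{with}\qquad\delta\circ b\neq0\;.
\]

\noindent\textbf{Step 2:} The alternative.

Let $Y:=K_\varphi F$ and let $\sigma:k_B\to Y$ generate $H^0\Gamma(Y)$. Suppose that the germ of $\sigma$ at $q$ is nonzero. A linear form on $H^0(Y_q)$ which is nonzero on it defines a morphism $Y\to F$, and this is an isomorphism on $\Gamma$. So $\varphi\sqsubseteq1$.

Otherwise $\sigma$ vanishes near $q$. Then its composition with $F[-n]\to k_B$ is zero, and it extends to $\bar\sigma:Z\to Y$. We choose the isomorphism $\LL Y\cong\LL F$ which takes $\sigma$ to $\sigma_0$. By uniqueness the composition $Z\to Y\to\LL Y\cong\LL F$ is $\delta$. Therefore $\LL(\bar\sigma\circ b)\neq0$, and Lemma \ref{lem:component} gives $r^{-1}\sqsubseteq\varphi$.
\end{proof}

We identify $H$ with the graded endomorphism algebra of $\LL F$. Let $L(\varphi)\subset H$ be the image of
\[
\Hom^*(F,K_\varphi F)\longrightarrow\Hom^*(F,\LL K_\varphi F)\cong H\;.
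\]
It has finite dimension, since $K_\varphi F$ is bounded and $H$ is of finite type. Since $H_0=k$, the relation $\psi\sqsubseteq\varphi$ implies $L(\psi)\subset L(\varphi)$. Composing $F\to K_\varphi F$ with the image of $F\to K_\psi F$ under $K_\varphi$ shows $L(\psi)L(\varphi)\subset L(\varphi\psi)$.

We now fix $r\geq1$ so large that Proposition \ref{prop:total} holds and that $L(r)$ contains $1$ and a set of generators of $H$. This is possible by \eqref{eq:lift} and Lemma \ref{lem:topology}. Then
\begin{equation}\label{eq:strict}
1\sqsubseteq\varphi\quad\Longrightarrow\quad L(\varphi)\subsetneq L(\varphi r)\;.
\end{equation}
Indeed, in case of equality $L(\varphi)$ would be a finite-dimensional left ideal of $H$ containing $1$. Applying Proposition \ref{prop:total} to $(wr)^{-1}y$ we also get
\begin{equation}\label{eq:cut}
w\sqsubseteq y\quad\text{or}\quad y\sqsubseteq wr\qquad\text{for all }w,y\in G\;.
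\end{equation}
The passage from such an almost total order to a quasimorphism is in the spirit of Ben Simon and Hartnick \cite{BH}.

\begin{proof}[Proof of Theorem \ref{thm:existence}]
\noindent\textbf{Step 1:} Counting chains.

For $x\sqsubseteq z$ let $\ell(x,z)\geq0$ be the largest length $l$ of a chain $w_1,\dots,w_l$ in $G$ with
\[
x\sqsubseteq w_1\;,\qquad w_ir\sqsubseteq w_{i+1}\;,\qquad w_lr\sqsubseteq z\;.
\]
The function $\ell$ is left-invariant. By \eqref{eq:strict} it is at most $\dim L(x^{-1}z)-\dim L(1)$. In particular it is finite and $\ell(x,x)=0$. We claim that for $x\sqsubseteq y\sqsubseteq z$
\begin{equation}\label{eq:additive}
0\leq\ell(x,z)-\ell(x,y)-\ell(y,z)\leq2\;.
\end{equation}
The first inequality follows by concatenating chains. For the second, take a chain of length $l$ from $x$ to $z$. Let $i$ be the largest index with $w_i\sqsubseteq y$, or $i=0$ if there is none. Then $\ell(x,y)\geq i-1$. If $i+2\leq l$, then \eqref{eq:cut} gives $y\sqsubseteq w_{i+1}r\sqsubseteq w_{i+2}$. So in every case $\ell(y,z)\geq l-i-1$, and the claim follows.

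\medskip
\noindent\textbf{Step 2:} The quasimorphism.

Any finite subset of $G$ has a lower bound, namely some $R_{-T}$. By \eqref{eq:additive} the numbers $\ell(w,y)-\ell(w,x)$, for $w$ a lower bound of $x$ and $y$, differ from each other by at most $4$. Let $\nu(x,y)$ be the largest of them. Then $\nu$ is left-invariant. Using a common lower bound of three elements we get
\[
|\nu(x,z)-\nu(x,y)-\nu(y,z)|\leq8\;.
\]
So $\varphi\mapsto\nu(1,\varphi)$ is a quasimorphism. If $x\sqsubseteq y$, then $\nu(x,y)\geq\ell(x,y)\geq0$. Moreover $\nu(1,r^j)\geq j$. The homogenization $\mu$ therefore satisfies $\mu(r)\geq1$, and $\mu(\varphi)\geq0$ whenever $1\preceq\varphi$.

The last property implies monotonicity for any homogeneous quasimorphism. Indeed, $\psi\preceq\varphi$ gives $1\preceq\psi^{-j}\varphi^j$ by bi-invariance. Hence $j(\mu(\varphi)-\mu(\psi))$ is bounded from below as $j\to\infty$. In particular $\mu(R_T)>0$ for large $T$.

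\medskip
\noindent\textbf{Step 3:} Finite fundamental group.

Let $p:\widetilde B\to B$ be the universal cover. Lifting isotopies defines a homomorphism $\varphi\mapsto\widetilde\varphi$. We pull back the quasimorphism $\mu$ constructed for $\widetilde B$. The result is nonzero, because the geodesic flow lifts to the geodesic flow.

Let $\widetilde F$ be the skyscraper sheaf at the base point of $\widetilde B$, chosen over $q$. Uniqueness in Theorem \ref{thm:GKS}(a) gives $K_\varphi F\cong p_*K_{\widetilde\varphi}\widetilde F$. If $1\preceq\varphi$, there is a morphism $F\to K_\varphi F$ which is nonzero on $\Gamma$. It is adjoint to a morphism
\[
\bigoplus_{y\in p^{-1}(q)}k_{\{y\}}\longrightarrow K_{\widetilde\varphi}\widetilde F\;,
\]
and one component of this is nonzero on $\Gamma$. Write $k_{\{y\}}=K_{\tau_y}\widetilde F$, where $\tau_y$ is induced by a fixed isotopy of $\widetilde B$ moving the base point to $y$. Then $\tau_y\sqsubseteq\widetilde\varphi$ for some $y$. Hence
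\[
\nu(1,\widetilde\varphi)\geq\min_y\nu(1,\tau_y)-8\;.
\]
Applying this to the powers of $\varphi$ gives $\mu(\widetilde\varphi)\geq0$. Monotonicity follows as in Step 2.
\end{proof}

\begin{Rmk}
The theorem needs no loop of contactomorphisms. It applies over $\Q$ to every simply connected rational homology sphere, for instance to $SU(3)/SO(3)$. The unit cotangent bundle of this manifold has no positive loop at all, by the integral Bott--Samelson theorem of \cite{FLS,Dah}. Proposition \ref{prop:total} is a contact relative of the bounds on the spectral norm for rank one spaces in \cite{She}.
\end{Rmk}

\section{Products}

For products the obstruction holds without any reference to Floer theory. The argument is a variant of the fragmentation method of \cite{EPZ}.

\begin{Prop}\label{prop:products}
Let $B=B_1\times B_2$ with factors of positive dimension. Then every homogeneous quasimorphism $\mu$ on $G$ which is monotone for $\leq$ vanishes.
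\end{Prop}

\begin{proof}
We use a product metric and view contact Hamiltonians as homogeneous functions of $(q_1,p_1,q_2,p_2)\in T^*B\setminus0$. We write $\mu(h)$ for the value of $\mu$ on the time one flow of $h$. It is monotone in $h$ and additive on commuting functions.

Choose smooth homogeneous functions $h_1,h_2\geq0$ of $|p_1|$ and $|p_2|$ with $h_i\leq\frac12|p_i|$ and $h_1+h_2>0$. They commute. If $\mu(h_1)=\mu(h_2)=0$, then $\mu$ vanishes on the geodesic flow and hence everywhere. By symmetry it is enough to treat $h_1$.

Let $f_1,\dots,f_m$ be a partition of unity on $B_2$ with supports in small balls. Fix an integer $T>0$, and for small $\eta>0$ put
\[
H_j:=f_j(q_2)\sqrt{|p_1|^2+\eta^2|p_2|^2}\;.
\]
There are $T$ isotopies of $B_2$ which move the support of $f_j$ to pairwise disjoint sets. The corresponding conjugates of $H_j$ commute, and their sum is at most $2|p|$ if $\eta$ is small. Hence $T\mu(H_j)\leq2\mu(R_1)$.

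The flow $\phi_j^t$ of $H_j$ preserves $|p_1|$ and moves $q_2$ with speed at most $\eta$. The path $\phi_1^t\cdots\phi_m^t$ is generated by
\[
\sum_jH_j\circ(\phi_1^t\cdots\phi_{j-1}^t)^{-1}\;.
\]
For $t\in[0,T]$ and small $\eta$ this is at least $\frac12|p_1|\geq h_1$. If $D_\mu$ denotes the defect of $\mu$, we obtain
\[
0\leq T\mu(h_1)\leq\sum_jT\mu(H_j)+mD_\mu\leq2m\,\mu(R_1)+mD_\mu\;.
\]
As $T$ is arbitrary, $\mu(h_1)=0$.
\end{proof}

\section{The dichotomy and obstructions to positive loops}

We return to $k=\Q$ and prove the theorems of the Introduction.

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
By Proposition \ref{prop:inert} the top cell is inert. Choose $\rho\leq\varepsilon$ and let $N=4m$ be as in Theorem \ref{thm:domination}. Given $\varphi$, choose $T$ with $\varphi\leq R_T$. Then $\varphi\preceq h$ for a product $h$ of $N$ conjugates of $R_\rho$. Replacing $R_\rho$ by $R_\varepsilon$ in each factor increases $h$.
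\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorem \ref{thm:existence} shows that (i) implies (ii).

Assume (ii), and let $\mu$ be an index with defect $D_\mu$. Every element of $G$ lies between $R_{-T}$ and $R_T$ for some integer $T$, so $\mu(R_1)>0$. Let $h$ be a product of $N$ conjugates of $R_1$, and let $T$ be an integer with $R_T\preceq h$. Then
\[
T\mu(R_1)\leq\mu(h)\leq N(\mu(R_1)+D_\mu)\;.
\]
This bounds $\s(h)$ in terms of $N$ and proves (iii).

If (i) fails, then Theorem \ref{thm:bounded} with $\varepsilon=1$ and $\varphi=R_T$ shows that (iii) fails.
\end{proof}

\begin{Cor}\label{cor:loops}
If $\Cont(S^*B)$ contains a positive loop, then $B$ satisfies \textup{(i)}.
\end{Cor}

\begin{proof}
A positive loop defines a central element $\gamma\in G$ with $R_\varepsilon\leq\gamma$ for some $\varepsilon>0$. So every product of $N$ conjugates of $R_\varepsilon$ is at most $\gamma^N$. If (i) fails, Theorem \ref{thm:bounded} gives $R_\varepsilon\gamma^N\preceq\gamma^N$. This contradicts Lemma \ref{lem:order}.
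\end{proof}

\begin{Rmk}
The corollary is not new. It is due to Chernov and Nemirovski \cite{CN} for infinite fundamental group and to Albers and Frauenfelder \cite{AF} for finite fundamental group. Integral versions are in \cite{FLS,Dah}. The proof above treats both cases together and uses no growth estimate.

Theorem \ref{thm:bounded} also shows that $\s$ is unbounded on a ball of the discriminant norm of Colin and Sandon \cite{CS} whenever (i) fails. Thus for these manifolds the spectral invariant of the unit gives no lower bound for the discriminant length beyond a fixed constant.
\end{Rmk}

\end{document}
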